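\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\bc}{\mathbf c}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\pf}{\noindent{\em Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{Irreducible modules for simple affine vertex operator algebras at all noncritical levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the irreducible $L(k,0)$--modules in the category $\cO$ for every simple Lie algebra $\g$ and every noncritical level $k$, admissible or not. The answer is given in terms of Kazhdan--Lusztig cells and nilpotent orbits. It follows that $L(k,0)$ is rational in the category $\cO$ only at admissible levels.
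\end{abstract}

\section{Introduction}

Let $L(k,0)$ be the simple vertex operator algebra of level $k\ne-h^\vee$ attached to a simple Lie algebra $\g$. For $k\in\Z_{\ge0}$ its irreducible modules are the integrable ones [FZ]. Adamovi\'c and Milas [AM] found its irreducible modules in the category $\cO$ for $\g=sl_2$ and admissible $k$, and conjectured that $L(k,0)$ is rational in $\cO$ at admissible levels for every $\g$. Arakawa [Ar] proved the conjecture and extended the classification to all admissible levels.

At non-admissible levels, classifications have been obtained for particular $\g$ and $k$, mostly from explicit singular vectors; see for example [AP], [ArM], [ADFLM]. Shan, Yan and Zhao [SYZ] conjectured a description of the vacuum block by a left cell, and Jin [J1] treated level $-1$ in type $D$. More recently the weights of the generators of the maximal ideal were determined [JSW], [J2], and so were the quasi-lisse levels [ADS]. These last results do not list the modules.

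The purpose of this paper is to classify the irreducible modules in $\cO$ for all $\g$, all noncritical $k$ and all blocks. Only $k+h^\vee\in\Q_{>0}$ needs to be considered. A weight $\lambda$ of such a level determines a two-sided cell of its integral Weyl group, hence by Lusztig's bijection an $sl_2$--triple $(e,h,f)$, and hence a number $b(\lambda)=|h/2|^2$. Our main result, Theorem \ref{main}, says that
\[
L(\lambda)\ \mbox{is an $L(k,0)$--module}\quad\Longleftrightarrow\quad b(\lambda)=b(k\Lambda_0).
\]
For $sl_n$ this is an elementary condition on the coordinates of $\lambda$.

The proof uses no formula for singular vectors. We show that an irreducible highest weight module has the same growth as the quotient of the universal vertex algebra by its annihilator. We then estimate the growth by viewing the numerator of the character as a heat kernel. The model is the theory of primitive ideals of $U(\g)$ due to Duflo, Borho--Kraft, Joseph and Vogan, with the growth of Kac and Wakimoto [KW] in place of Gelfand--Kirillov dimension. Annihilators of affine highest weight modules were studied through vertex algebra ideals by Frenkel and Malikov [FM]. Lemma \ref{socle} adapts an idea used in [CEO] for tensor ideals of quantum groups.

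\section{Preliminaries}

\subsection{Affine vertex operator algebras}

Normalize the invariant form of $\g$ by $(\theta,\theta)=2$ and identify $\h$ with $\h^*$. Let $\hg$ be the affine Kac--Moody algebra, $\hat\rho$ its Weyl vector, and $M(\lambda)$, $L(\lambda)$ its Verma and irreducible modules. All weights have level $k$. Let $V=M(k,0)$ be the universal affine vertex operator algebra. Its ideals are its $\hg$--submodules, and $L(k,0)=L(k\Lambda_0)$ is its unique simple quotient. Modules for vertex algebras are weak modules.

Put $\kappa=k+h^\vee$. If $\kappa\notin\Q_{\ge0}$, then $V$ is simple [GK], so every $L(\lambda)$ is an $L(k,0)$--module. {\em Unless stated otherwise we assume $\kappa\in\Q_{>0}$.}

For homogeneous $u\in V$ let $u[i]$ be the mode of $u$ that raises the conformal degree by $i$. Define the ideal
\[
I_\lambda=\{u\in V: Y(u,z)=0\mbox{ on }L(\lambda)\},\qquad V_\lambda=V/I_\lambda .
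\]
Then $L(\lambda)$ is an $L(k,0)$--module if and only if $V_\lambda=L(k,0)$. By locality, the vectors killed by $Y(u,z)$ form a submodule. So if $Y(u,z)$ kills one nonzero vector of $L(\lambda)$, then $u\in I_\lambda$.

We regard a root $\alpha+n\delta$ as the affine function $\alpha(x)+n$ on $\h_{\mathbb R}$. Let $\A_0$ be the open alcove on which all positive roots are positive. A point $x\in\A_0$ grades any module $M$ of highest weight $\lambda$: the {\em $x$--degree} of $M_{\lambda-\beta}$ is $\beta(x)$. For a graded space $M$ put $\chi_M(\tau)=\sum_m\dim M_m\exp(-\tau m)$ and define its {\em growth} by
\[
\gamma(M)=\limsup_{\tau\to0^+}\tau\log\chi_M(\tau)
=\limsup_{m\to\infty}\frac{(\log\dim M_{\le m})^2}{4m}.
\]
We write $\gamma_x$ when the $x$--degree is used. Quotients of $V$ are graded by conformal weight. The function $\chi_0=\chi_{M(\lambda)}$ does not depend on $\lambda$, and $\tau\log\chi_0(\tau)\to\pi^2\dim\g/6$.

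\subsection{Integral Weyl groups and characters}

A real root $\beta$ is {\em integral} for $\lambda$ if $\langle\lambda+\hat\rho,\beta^\vee\rangle\in\Z$. Let $W$ be the group generated by the reflections in the integral roots, and let $\fa\subset\h_{\mathbb R}$ be the span of their finite parts. Then $W$ acts on $\fa$ as an affine Weyl group, possibly reducible or trivial. Its simple reflections are those in the walls of the alcove $\A\subset\fa$ containing the orthogonal projection of $\A_0$. The projection of $x\in\A_0$ is again written $x$.

The orbit $W\cdot\lambda$ contains a unique weight $\lambda^+$ with $\langle\lambda^++\hat\rho,\beta^\vee\rangle\ge0$ for all positive integral $\beta$. Its stabilizer $W_0$ is a finite standard parabolic subgroup; let $w_0$ be its longest element. Let $Z$ be the set of longest representatives of $W/W_0$. The {\em label} of $\lambda$ is the $z\in Z$ with $\lambda=z\cdot\lambda^+$. We put $L_z=L(z\cdot\lambda^+)$ and $I_z=I_{z\cdot\lambda^+}$.

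Let $C_z=\sum_yP_{y,z}(1)\,y$ be the Kazhdan--Lusztig basis of $\C[W]$, so that $C_s=1+s$. Let $D_z$ be the dual functionals. We have $C_wC_y=\sum_zm_{w,y}^zC_z$ with $m_{w,y}^z\in\Z_{\ge0}$. The $C_z$ with $z\in Z$ span $\C[W]C_{w_0}$. The character formula of Kashiwara and Tanisaki [KT] reads
\begin{equation}\label{KT}
\ch L_z=\sum_{w\in W}D_z(w)\ch M(w\cdot\lambda^+)\qquad(z\in Z).
\end{equation}
For $z\notin Z$ the right side is zero.

Let $\epsilon$ be the augmentation of $\C[W]$. The norm $\sum_z|D_z(\cdot)|\,\epsilon(C_z)$ is submultiplicative and equals $3$ on a simple reflection. Hence
\begin{equation}\label{exp}
\sum_z|D_z(w)|\,\epsilon(C_z)\le3^{\ell(w)}.
\end{equation}

\subsection{Cells and nilpotent orbits}\label{cells}

Let $\le_L$ be the preorder generated by: $z\le_Ly$ if $C_z$ occurs in some $C_sC_y$. Left, right and two-sided cells are defined as usual; the cell $\{1\}$ is the largest.

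Take a special vertex of $\A$ as the origin of $\fa$. Then $W=\overline W\ltimes Q$, where $Q$ is the root lattice of the root system $\Phi\subset\fa$ formed by the vectors $q_\alpha\alpha^\vee$. Here $\alpha$ runs over the finite parts of the integral roots, and $q_\alpha$ is the denominator of $2\kappa/(\alpha,\alpha)$. Let $G$ be the simply connected group with root system $\Phi$, and $\mathfrak G$ its Lie algebra. We identify its Cartan subalgebra with $\fa_\C$ by the form $(\ ,\ )$.

Lusztig [L2] attaches to each two-sided cell $\bc$ of $W$ a nilpotent orbit in $\mathfrak G$. This is a bijection, and it takes the order on cells to the closure order [B2, Theorem 4].

\begin{definition}
Let $(e,h,f)$, $h\in\fa$, be an $sl_2$--triple for the orbit attached to $\bc$. Put $b(\bc)=|h/2|^2$. For a weight $\lambda$ put $b(\lambda)=b(\bc)$, where $\bc$ contains the label of $\lambda$.
\end{definition}

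We use the following known results.

\medskip\noindent
{\bf (C1)} (Optimality of $h$; [Ke], [Pr].) If $\xi\in\fa$ and $e$ is conjugate into $\bigoplus_{(\beta,\xi)\ge1}\mathfrak G_\beta$, then $|\xi|\ge|h/2|$. Equality holds only if $\xi$ is conjugate to $h/2$.

\medskip\noindent
{\bf (C2)} (The asymptotic ring; [L1].) Elements of $\bc$ comparable under $\le_L$ lie in one left cell. There are finitely many left cells in $\bc$. Each contains one distinguished involution $d$ and meets every right cell in $\bc$. There is an algebra $J_\bc$ with basis $t_z$ $(z\in\bc)$ and anti-involution $t_z^*=t_{z^{-1}}$. The $t_d$ are orthogonal idempotents with sum $1$, and $J_\bc t_d$ is spanned by the $t_z$ with $z$ in the left cell of $d$. The coefficient of $t_z$ in $t_wt_y$ is an integer between $0$ and $m^z_{w,y}$, and equals that of $t_y$ in $t_w^*t_z$. There is a homomorphism $\phi:\C[W]\to J_\bc$ such that
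\begin{equation}\label{phi}
\phi(C_w)t_y=\sum_{z\in\Gamma}m_{w,y}^zt_z
\end{equation}
for every left cell $\Gamma\subset\bc$ and $y\in\Gamma$. We regard $J_\bc$--modules as $W$--modules through $\phi$. The same statements hold for the extended group $\widetilde W=\overline W\ltimes P=\Omega\ltimes W$, where $P$ is the weight lattice of $\Phi$, with the algebra $\widetilde J_\bc=\Omega\ltimes J_\bc$.

\medskip\noindent
{\bf (C3)} ([L2, Theorems 4.2 and 4.8] with the Hecke parameter specialized to $1$, and [Ka].) Let $\sigma\in G$ be semisimple and centralize $(e,h,f)$. Conjugate so that $\sigma$ lies in the maximal torus. Let $\mathcal B^\sigma_e$ be the Springer fibre of $e$ for $Z_G(\sigma)$, with the Springer action trivial on $H^0$, and put
\[
K(e,\sigma)=\mathrm{Ind}_{\overline W_\sigma\ltimes P}^{\widetilde W}
\big(\sigma\otimes\mathrm{sgn}\otimes H^*(\mathcal B_e^\sigma)\big).
\]
Every simple $\widetilde J_\bc$--module has the same $\widetilde W$--composition factors as a direct summand of some $K(e,\sigma)$. For every $\sigma$, the summand of invariants of $\pi_0(Z_G(e,\sigma))$ arises in this way.

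\medskip\noindent
{\bf (C4)} ([BM].) Let $\mathfrak p$ be a parabolic subalgebra of a reductive Lie algebra. Consider the part of $H^*(\mathcal B_e)$ on which the Weyl group of the Levi factor of $\mathfrak p$ acts by the sign character. Up to a shift, it is the cohomology of the variety of conjugates of $\mathfrak p$ whose nilradical contains $e$, compatibly with the action of the centralizer of $e$.

\medskip\noindent
{\bf (C5)} ([LX]; [B1, Theorems 1 and 3], read in the Grothendieck ring.) Exactly one distinguished involution $d_0\in\bc$ has no descent in $\overline W$. Let $F=Z_G(e,h,f)$. The algebra $t_{d_0}\widetilde J_\bc t_{d_0}$ is isomorphic to the algebra of regular class functions on $F$, its basis elements $t_w$ going to the irreducible characters. If $U$ is a $G$--module with weights in $Q$, then $\ch U$ is central in $\C[\widetilde W]$, and $\phi(\ch U)t_{d_0}$ goes to $g\mapsto\mathrm{tr}(g_0g,U)$. Here $g_0$ is a fixed central element of $F$ with $g_0^2=1$; it accounts for the signs $(-1)^{\ell(w)-\ell(d_0)}$.

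\begin{lemma}\label{mono}
We have $b(\lambda)\le b(\lambda^+)$, with equality if and only if the label of $\lambda$ lies in the left cell of $w_0$.
\end{lemma}
\pf The label $z$ satisfies $z\le_Lw_0$. If $z$ is not in the left cell of $w_0$, then by (C2) its two-sided cell is strictly smaller. Its orbit then lies in the boundary of the orbit $Ge$ attached to $w_0$. Now $\overline{Ge}=G\cdot\bigoplus_{(\beta,h/2)\ge1}\mathfrak G_\beta$, and a nilpotent orbit is determined by the conjugacy class of its $h$. So (C1) gives strict inequality. \qed

\section{Irreducible $L(k,0)$--modules in the category $\cO$}

\subsection{Annihilators}

\begin{lemma}\label{twist}
If $z,y\in Z$ and $z\le_Ly$, then $I_z\subset I_y$.
\end{lemma}
\pf We use Arkhipov's twisting functors. Let $\alpha$ be a simple root of $\hg$, and suppose that $f_\alpha$ acts injectively on $L=L_z$. The localization $L[f_\alpha^{-1}]$ is a smooth $\hg$--module, hence a $V$--module.

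We claim that $I_z$ kills it. The operator $\mathrm{ad}f_\alpha$ preserves the span of the modes of $I_z$. It is locally nilpotent there, because each $V_{\le n}$ has finitely many $\h$--weights. If $X$ is in this span, $(\mathrm{ad}f_\alpha)^NX=0$ and $v\in L$, then
\[
f_\alpha^{m+N}Xf_\alpha^{-m}v=\sum_{j<N}\binom{m+N}{j}\big((\mathrm{ad}f_\alpha)^jX\big)f_\alpha^{N-j}v=0 .
\]
This proves the claim.

Let $T_\alpha L$ be $L[f_\alpha^{-1}]/L$ twisted by the standard automorphism of $\hg$ lifting $s_\alpha$. That automorphism comes from an inner automorphism of $\g$, composed with a spectral flow if $\alpha=\alpha_0$. Inner automorphisms preserve every ideal of $V$, and so does the operator $\Delta(\theta^\vee,z)$ of [Li] which implements spectral flow. Hence $I_z$ kills $T_\alpha L$. Since $L$ is free over $\C[f_\alpha]$, (\ref{KT}) gives
\begin{equation}\label{Tch}
\ch T_\alpha L=\sum_wD_z(w)\ch M(s_\alpha w\cdot\lambda^+).
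\end{equation}
In particular $T_\alpha L$ lies in $\cO$.

Suppose $\alpha$ is not integral. Then $f_\alpha$ is injective, since otherwise it would be locally nilpotent on $L$. The reflection $s_\alpha$ carries the positive integral roots of $\lambda^+$ onto those of $s_\alpha\cdot\lambda^+$, so it preserves labels. Thus (\ref{Tch}) is the character of $L(s_\alpha z\cdot\lambda^+)$. By symmetry this module has the same annihilator as $L_z$.

To prove the lemma we may assume that $z\ne y$ and that $C_z$ occurs in $C_sC_y$, where $s=s_\beta$ is simple in $W$. If $\beta$ is not simple for $\hg$, choose a simple root $\alpha$ with $(\alpha,\beta)>0$. It is not integral, because distinct simple integral roots have nonpositive product. Applying $s_\alpha$ lowers the height of $\beta$ and changes neither labels nor annihilators. So we may assume that $\beta$ is simple for $\hg$.

For $\alpha=\beta$ the right side of (\ref{Tch}) equals
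\begin{equation}\label{Wact}
\sum_{y'\in Z}D_z(sC_{y'})\ch L_{y'},
\end{equation}
in which $\ch L_y$ has a positive coefficient. If $f_\beta$ were not injective on $L_z$, then $\ch L_z$ would be $s$--invariant and this sum would be $-\ch L_z$. Hence $f_\beta$ is injective, $L_y$ is a subquotient of $T_\beta L_z$, and $I_z\subset I_y$. \qed

\begin{lemma}\label{socle}
The algebra $V_\lambda$ has a smallest nonzero ideal. It is isomorphic to $L(\mu)$ for some $\mu$ in the integral Weyl group orbit of $k\Lambda_0$, and $I_\mu=I_\lambda$.
\end{lemma}
\pf {\em Step 1. Every nonzero quotient $A$ of $V$ has an irreducible submodule.}

In this step $W$ and $Z$ refer to $k\Lambda_0$, so $\overline W$ is the Weyl group of $\g$. Since $\kappa>0$, each $L_z$ has a projective cover $\mathcal P_z$. By [Fi], a block with a dominant weight and finite stabilizer depends, together with its Verma modules, only on the Coxeter group $W$ and on $W_0$. So our block is equivalent to an integral block of positive level for an untwisted affine algebra.

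For such a block, Koszul duality [SVV] gives the following. Let $\mathcal P$ be the sum of the $\mathcal P_z$ over a lower Bruhat interval of $Z$. Then $B=\mathrm{End}(\mathcal P)$ is the Ext--algebra of the intersection complexes of the corresponding Schubert varieties. In particular it is nonnegatively graded with radical $B_{>0}$. The module $\mathrm{Hom}(\mathcal P,M(y\cdot\lambda^+))$ is graded, and its graded composition multiplicities are $p_{y,z}(v)=v^{\ell(z)-\ell(y)}P_{y,z}(v^{-2})$.

Let $y$ be the label of $k\Lambda_0$; it is minimal in $\overline Wy$. Inducing the BGG resolution of the trivial $\g$--module resolves $V$ by the Verma modules with labels $wy$, $w\in\overline W$. The differentials are homogeneous of degree one, since $p_{y',y''}\in\{0,v\}$ when $\ell(y'')=\ell(y')+1$. Hence $\mathrm{Hom}(\mathcal P,V)$ is graded, with multiplicities
\[
\sum_{w\in\overline W}(-v)^{\ell(w)}p_{wy,z}(v).
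\]
This is zero unless $z$ is minimal in $\overline Wz$, and then it is an antispherical Kazhdan--Lusztig polynomial. The degrees of those polynomials are at most the number $N$ of positive roots of $\g$ [CEO]. So $(\mathrm{rad}\,B)^{N+1}$ kills $\mathrm{Hom}(\mathcal P,V)$, whatever the interval.

We can therefore choose a nonzero composite $\mathcal P_{z_j}\to\cdots\to\mathcal P_{z_0}\to A$, in which the maps between projectives are not isomorphisms, with $j$ maximal. It kills the radical of $\mathcal P_{z_j}$, so its image is irreducible.

{\em Step 2.} Let $I,I'$ be ideals of $V_\lambda$ with $Y(I,z)I'=0$. By associativity $Y(I,z_1)Y(I',z_2)=0$ on $L(\lambda)$. If $I'\ne0$, the images of its modes span $L(\lambda)$, and so $I=0$. Thus two nonzero ideals have nonzero intersection, and $V_\lambda$ acts faithfully on each nonzero ideal. Apply this to the irreducible submodule from Step 1. \qed

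\subsection{Growth of modules}

Fix $x\in\A_0$. Note that $|\alpha(x)|<1$ for all roots $\alpha$ of $\g$.

\begin{lemma}\label{upper}
Let $A$ be a quotient of $V$ and let $\varepsilon>0$. There is a constant $C$ such that
\[
\chi_M(\tau)\le C\exp\big((\gamma(A)+\varepsilon)/\tau\big)
\]
for $0<\tau\le1$ and all highest weight $A$--modules $M$.
\end{lemma}
\pf Let $v$ be the highest weight vector. Let $F^r_n$ be the span of the vectors $a_1(-n_1)\cdots a_j(-n_j)v$ with $j\le r$, $a_i\in\g$, $n_i\ge0$ and $\sum n_i=n$. We claim that
\begin{equation}\label{span}
F^r_n\subset\mathrm{span}\{u[n]v:\ u\in A_{\le n+r}\}.
\end{equation}
For $u=a_1(-j_1-1)\cdots a_r(-j_r-1){\bf1}$ the normally ordered product formula gives
\[
u[n]v\equiv\sum_{n_1+\dots+n_r=n,\ n_i\ge0}\ \prod_i\binom{n_i-1}{j_i}\,a_1(-n_1)\cdots a_r(-n_r)v\pmod{F_n^{r-1}}.
\]
The products with $\sum j_i\le n$ span the polynomials of degree at most $n$ in $n_1,\dots,n_r$. These include $\prod_i\binom{n_i}{m_i}$ for $\sum m_i=n$, which is the delta function at $(m_i)$ on the range of summation. So (\ref{span}) follows by induction on $r$.

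Fix an integer $R\ge1$. Order a root basis of $\hat{\mathfrak n}_-$ so that the finitely many elements of $x$--degree at most $R$ stand on the left. Consider a PBW monomial of $x$--degree at most $m$. There are polynomially many choices for its left part. Its right part has $r\le m/R$ factors and conformal degree $n\le m+r$. By (\ref{span}),
\[
\dim M_{\le m}\le p_R(m)\dim A_{\le(1+2/R)m}
\]
for a polynomial $p_R$ independent of $M$. Take $R$ large and sum over $m$. \qed

\begin{proposition}\label{growth}
For every $\lambda$ we have $\gamma(V_\lambda)=\gamma_x(L(\lambda))$.
\end{proposition}
\pf Put $A=V_\lambda$, and let $v$ be the highest weight vector of $L=L(\lambda)$. By Lemma \ref{upper} it suffices to prove $\gamma(A)\le\gamma_x(L)$.

Let $n_0$ be the lowest conformal weight of the smallest nonzero ideal of $A$. Since $A_{\le n_0}$ is finite-dimensional, there is $j_0$ such that every nonzero homogeneous $u'\in A_{\le n_0}$ has $u'[i]v\ne0$ for some $i\le j_0$.

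Let $\g_+$ be the span of the $a(m)$, $m>0$. A nonzero vector of $A_n$ killed by $\g_+$ generates an ideal with weights $\ge n$, so $n\le n_0$. Dually, the graded dual $A^*$ is generated by $A^*_{\le n_0}$ under $\g_+$. Fix $R\ge1$, and let $X\subset A^*$ be generated from $A^*_{\le n_0}$ by the $a(m)$ with $m>R$. By the PBW theorem,
\[
\dim A_{\le n}\le p_R(n)\dim X_{\le n}
\]
for some polynomial $p_R$.

Choose an $\h$--stable subspace $X'_n\subset A_n$ perfectly paired with $X_n$, and put $r=\lfloor n/R\rfloor$. The $\h$--weights $\nu$ of $X'_n$ satisfy $|\nu(x)|\le r+n_0$. For every nonzero $u\in X_n'$ there is a nonzero vector
\[
u'=a_1(m_1)\cdots a_j(m_j)u\in A_{\le n_0},\qquad j\le r,\quad m_i>0,\quad\sum m_i\le n .
\]
Let $U_r(\g)$ be the PBW filtration. We claim that
\begin{equation}\label{inj}
u\longmapsto\big(u[i]\,|_{U_r(\g)v}\big)_{0\le i\le n+j_0}
\end{equation}
is injective on $X'_n$. For $m\ge0$ we have
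\[
(a(m)u)[i]=\sum_{l=0}^m(-1)^{m-l}\binom ml\big[a(l),u[i+l]\big].
\]
So if $u[i]$ kills $U_r(\g)v$ for all $i\le i_0$, then $(a(m)u)[i]$ kills $U_{r-1}(\g)v$ for all $i\le i_0-m$. A nonzero $u$ in the kernel of (\ref{inj}) would thus give $u'[i]v=0$ for all $i\le j_0$, which is impossible.

The operators in (\ref{inj}) take values of $x$--degree at most $n+j_0+2r+n_0$, and $\dim U_r(\g)$ is polynomial in $r$. Hence $\dim A_{\le n}$ is at most a polynomial in $n$ times $\dim L_{\le(1+2/R)n+j_0+n_0}$. This gives $\gamma(A)\le(1+2/R)\gamma_x(L)$ for every $R$. \qed

\subsection{Characters and the heat kernel}

For $T>0$ and $x,y\in\fa$ put
\[
K_T(x,y)=(4\pi T)^{-\dim\fa/2}\exp(-|x-y|^2/4T),
\]
\[
\Theta(T,x,y)=\sum_{w\in W}K_T(x,wy)\,w=\sum_{z\in W}u_z(T,x,y)\,C_z .
\]
The coefficient $K_T(x,wy)$ decays like a Gaussian in $\ell(w)$. Together with (\ref{exp}), this justifies all rearrangements of sums below. Unfolding the integral over $\fa$ into alcoves gives
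\begin{equation}\label{semi}
\Theta(T+T',x,y)=\int_\A\Theta(T,x,x')\,\Theta(T',x',y)\,dx'.
\end{equation}

Let $y_0\in\overline\A$ be the projection to $\fa$ of the finite part of $(\lambda^++\hat\rho)/\kappa$. Its stabilizer is $W_0$. For $x\in\A_0$ we have
\[
(z\cdot\lambda^+-w\cdot\lambda^+)(x)=\tfrac\kappa2\big(|x-wy_0|^2-|x-zy_0|^2\big),
\]
as one checks for a single reflection. Hence (\ref{KT}) becomes
\begin{equation}\label{heat}
u_z(T,x,y_0)=K_T(x,zy_0)\,\frac{\chi_{L_z}(\tau)}{\chi_0(\tau)},\qquad T=\frac1{2\kappa\tau},\quad z\in Z,\ x\in\A_0 .
\end{equation}

\begin{lemma}\label{pos}
We have $u_z(T,x,y)\ge0$ for all $z\in W$ and $x,y\in\overline\A$.
\end{lemma}
\pf The function $u_z$ is a product over the irreducible factors of $W$, so assume $W$ irreducible. After rescaling, $W$ and $\A$ are the Weyl group and fundamental alcove of an untwisted affine algebra. Apply (\ref{heat}) to the dominant integral weights of that algebra, of all levels. For these $Z=W$, and the points $y_0$ are dense in $\A$. The claim follows by continuity. \qed

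Let $E$ be a finite-dimensional $W$--module. For $\xi\in\fa$ let $E_\xi$ be the generalized eigenspace of $Q$ for the character $\nu\mapsto\exp 2\pi i(\xi,\nu)$. Call $\xi$ a {\em frequency} of $E$ if its stabilizer $\overline W_\xi$ fixes a nonzero vector of $E_\xi$. The frequencies of $E$ are those of its composition factors. Call $E$ {\em tempered} if all eigenvalues of $Q$ have modulus one. In that case let $r(E)$ be the least value of $|\xi|^2$ on the frequencies. Write $\Theta_E$ for the action of $\Theta$ on $E$.

\begin{lemma}\label{poisson}
Let $E\neq0$ be tempered.

(a) If $E$ is irreducible, then as $T\to\infty$ the function $\exp(4\pi^2r(E)T)\,\Theta_E(T,x,y)$ converges uniformly to a nonzero real analytic function of $(x,y)$.

(b) In general this function is bounded by a polynomial in $T$, for $T\ge1$ and $x,y\in\overline\A$.
\end{lemma}
\pf (a) Here $Q$ acts semisimply. Let $\pi_\xi$ be the projection onto $E_\xi$. Poisson summation over $Q$ gives
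\[
\Theta_E=\frac1{\mathrm{vol}(\fa/Q)}\sum_\xi\exp(-4\pi^2|\xi|^2T)\sum_{w\in\overline W}\exp\big(2\pi i(\xi,x-wy)\big)\,\pi_\xi w .
\]
Distinct pairs $(\xi,\overline W_\xi w)$ give linearly independent exponentials in $(x,y)$. The coefficient of such an exponential is $\big(\sum_{w'\in\overline W_\xi}\pi_\xi w'\big)w$, which is nonzero exactly when $\xi$ is a frequency.

(b) Let $S_T$ be the integral operator with kernel $\Theta_E(T,\cdot,\cdot)$ on continuous functions $\overline\A\to E$. By (\ref{semi}), $S_n=S_1^n$. A composition series of $E$ makes $S_1$ block triangular. By (a), the $n$-th powers of its diagonal blocks have norm $O(\exp(-4\pi^2r(E)n))$. So $\|S_n\|=O(n^{\dim E}\exp(-4\pi^2r(E)n))$. Finally $\Theta_E(T,\cdot,y)=S_n\Theta_E(T-n,\cdot,y)$ with $1\le T-n\le2$. \qed

\subsection{Modules attached to a two-sided cell}

A function of $z\in\bc$ is called {\em moderate} if it is bounded by a polynomial in $\ell(z)$.

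\begin{proposition}\label{cellmod}
Let $\bc$ be a two-sided cell of $W$.

(a) Every frequency $\xi$ of a finite-dimensional $\widetilde J_\bc$--module has $|\xi|^2\ge b(\bc)$.

(b) There is a matrix coefficient $\psi$ of a tempered finite-dimensional $\widetilde J_\bc$--module such that $\psi(t_z)\ge1$ for all $z\in\bc$ and $\psi(t_z)$ is moderate.

(c) There is a tempered finite-dimensional $\widetilde J_\bc$--module $E$ such that $r(E)=b(\bc)$ and the operator norm $\|t_z\|_E$ is moderate.
\end{proposition}
\pf (a) By (C3), $\xi$ is a frequency of some $K(e,\sigma)$. After conjugating $(e,\sigma)$, we may assume that $\sigma\in\exp(2\pi i\xi)Z(G)$ and that the sign character of $\overline W_\xi$ occurs in $H^*(\mathcal B^\sigma_e)$. The roots of $Z_G(\sigma)$ are the $\beta$ with $(\beta,\xi)\in\Z$. Apply (C4) to the parabolic subalgebra defined by $(\beta,\xi)\ge0$. It shows that $e$ is conjugate into $\bigoplus_{(\beta,\xi)\ge1}\mathfrak G_\beta$. Now use (C1).

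For the other parts we identify $t_{d_0}\widetilde J_\bc t_{d_0}$ with class functions on $F$ by (C5). Inequalities in $\widetilde J_\bc$ are meant coefficientwise. For each distinguished involution $d$ choose a basis element of $t_{d_0}J_\bc t_d$, taking $t_{d_0}$ when $d=d_0$. Let $\eta$ be their sum. Then $\eta\ge t_{d_0}$ and $\eta^*\eta\ge1$.

{\em Claim. For fixed $t_a\in t_{d_0}\widetilde J_\bc$ and $t_{a'}\in\widetilde J_\bc t_{d_0}$, the value $(t_at_zt_{a'})(1)$ is moderate.}

Let $n$ be the coefficient of $t_y$ in $t_at_z$. By (C2),
\[
n\,\epsilon(C_y)\le\epsilon(C_a)\epsilon(C_z),\qquad n\,\epsilon(C_z)\le\epsilon(C_a)\epsilon(C_y).
\]
So $n\le\epsilon(C_a)$, and similarly on the right. Thus $t_at_zt_{a'}$ is a combination, with bounded coefficients, of the polynomially many $t_w$ with $\ell(w)\le\ell(z)+\ell(a)+\ell(a')$.

It remains to bound the degree $t_w(1)$. Put $X=\phi(\sum_{\omega\in\Omega}\omega+\sum_sC_s)$. Since $t_w$ occurs in $\phi(C_w)$, it occurs in $X^j$ for $j=\ell(w)+1$. Hence it occurs in $(\eta X\eta^*)^j\ge t_{d_0}X^jt_{d_0}$. So $t_w$ is a constituent of the $j$-th tensor power of a fixed representation of the reductive group $F$. By Weyl's dimension formula its degree is polynomially bounded in $j$. This proves the claim.

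(b) Put $\psi(t)=(\eta t\eta^*)(1)$. We have $\eta t_z\eta^*\ne0$ because $\eta^*\eta t_z\eta^*\eta\ge t_z$. So $\psi(t_z)\ge1$, and it is moderate by the claim. The elements $\phi(\ch U)$ are central in $\widetilde J_\bc$, and $\widetilde J_\bc$ is a finite module over the algebra they span: by (\ref{phi}) it is a subquotient of $\C[\widetilde W]$, which is finite over $\C[Q]^{\overline W}$. By (C5), $\psi$ vanishes on the ideal generated by all $\phi(\ch U)-\mathrm{tr}(g_0,U)$. The quotient by this ideal is finite-dimensional, and it is tempered because $g_0$ has finite order.

(c) Take $\sigma=\exp(\pi ih)$, which centralizes the triple and has finite order. Let $E$ be the simple module that corresponds in (C3) to the invariants in $K(e,\sigma)$. It is tempered. For $\xi=h/2$ the variety in (C4) is nonempty, so its $H^0$ has nonzero invariants. Thus $h/2$ is a frequency of $E$, and $r(E)=b(\bc)$ by (a).

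Because of $H^0(\mathcal B_e^\sigma)$, the sign character of $\overline W$ occurs in $E$. So $\sum_s(1+s)E\ne E$, where $s$ runs over the simple reflections of $\overline W$. Each $d\ne d_0$ has such an $s$ as a descent, and then $2t_d=\phi(1+s)t_d$. It follows that $t_{d_0}E\ne0$.

Hence $t_{d_0}E$ is a line, on which class functions act by evaluation at a semisimple $g\in F$. Comparing the actions of the $\ch U$, we see that $g_0g$ and $\sigma$ are conjugate modulo $Z(G)$. So $g$ has finite order. As $E$ is simple, the matrix entries of $t_z$ on $E$ are fixed linear combinations of the numbers $(t_at_zt_{a'})(g)$. These have modulus at most $(t_at_zt_{a'})(1)$, and the claim applies. \qed

\subsection{Fundamental lemma}

For a real number $b$ put
\[
\gamma_b=\frac{\pi^2}6\Big(\dim\g-\frac{12\,b}\kappa\Big).
\]

\begin{lemma}\label{fund}
For every $\lambda$ we have $\gamma(V_\lambda)\ge\gamma_{b(\lambda)}$. Equality holds if the label of $\lambda$ lies in the left cell of $w_0$.
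\end{lemma}
\pf If $W$ is trivial, then $L(\lambda)=M(\lambda)$ and $b(\lambda)=0$, so Proposition \ref{growth} applies. Otherwise let $\Gamma\subset\bc$ be the left and two-sided cells of the label, and put $b=b(\bc)$. We have $\Gamma\subset Z$. Note that $4\pi^2bT=2\pi^2b/\kappa\tau$.

{\em Step 1. The upper bound when $w_0\in\Gamma$.}
Since $W_0$ fixes $y_0$, we have $\Theta(T,x,y_0)C_{w_0}=|W_0|\,\Theta(T,x,y_0)$. With $\psi$ as in Proposition \ref{cellmod}(b), formula (\ref{phi}) gives
\[
\sum_{z\in\Gamma}u_z(T,x,y_0)\psi(t_z)=\frac1{|W_0|}\sum_wK_T(x,wy_0)\,\psi(\phi(w)t_{w_0}).
\]
By Proposition \ref{cellmod}(a) and Lemma \ref{poisson}(b), the right side is at most a polynomial in $T$ times $\exp(-4\pi^2bT)$. The terms on the left are nonnegative and $\psi(t_z)\ge1$, so each $u_z(T,x,y_0)$ with $z\in\Gamma$ obeys the same bound. By (\ref{heat}) and Proposition \ref{growth}, $\gamma(V_\lambda)=\gamma_x(L(\lambda))\le\gamma_b$.

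{\em Step 2. The lower bound.}
Take $E$ as in Proposition \ref{cellmod}(c), and $N$ with $\|t_z\|_E=O((1+\ell(z))^N)$. Put
\[
\Big|\sum a_zt_z\Big|_N=\sum|a_z|(1+\ell(z))^N .
\]
Below, $c_1,c_2,\dots$ are positive constants.

Apply Lemma \ref{poisson}(a) to a composition factor of $E$ with $r=b$. Its limit function is analytic and nonzero. So there are $x\in\A_0$ and a closed ball $\mathbb B$ in the projection of $\A_0$ such that
\begin{equation}\label{low}
\|\Theta_E(T,x,x')\|\ge c_1\exp(-4\pi^2bT)\qquad(x'\in\mathbb B,\ T\mbox{ large}).
\end{equation}

Choose a finite set $\Gamma'\subset\Gamma$ meeting every right cell of $\bc$, and put $\zeta=\sum_{a\in\Gamma'}t_a$. Then $\zeta\zeta^*\ge1$, so $t_y\zeta\ne0$ for all $y\in\bc$. If $t_z$ occurs in $t_yt_a$, then $t_y$ occurs in $t_zt_a^*$, so $\ell(z)\ge\ell(y)-\ell(a)$. Therefore $|t_y\zeta|_N\ge c_2\|t_y\|_E$. Since $\phi(C_w)\ge0$, it follows that
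\begin{equation}\label{dom}
|\phi(C_w)\zeta|_N\ge c_2\|\phi(C_w)\|_E\qquad(w\in W).
\end{equation}

By (\ref{heat}), $u_a(1,x',y_0)\ge c_3$ for $a\in\Gamma'$ and $x'\in\mathbb B$. By (\ref{semi}),
\[
u_z(T+1,x,y_0)=\int_\A\sum_{w,a\in W}m^z_{w,a}\,u_w(T,x,x')\,u_a(1,x',y_0)\,dx' .
\]
All terms are nonnegative by Lemma \ref{pos}. Keep only those with $a\in\Gamma'$ and $x'\in\mathbb B$. Using (\ref{phi}), (\ref{dom}) and (\ref{low}) in turn, we get for large $T$
\begin{align*}
\sum_{z\in\Gamma}(1+\ell(z))^Nu_z(T+1,x,y_0)
&\ge c_3\int_{\mathbb B}\sum_wu_w(T,x,x')\,|\phi(C_w)\zeta|_N\,dx'\\
&\ge c_2c_3\int_{\mathbb B}\|\Theta_E(T,x,x')\|\,dx'\\
&\ge c_4\exp(-4\pi^2bT).
\end{align*}

On the other hand, every $L_z$ with $z\in\Gamma$ is a $V_\lambda$--module by Lemma \ref{twist}. The sum $\sum_z(1+\ell(z))^NK_T(x,zy_0)$ is bounded by a polynomial $p(T)$ for $T\ge1$. So (\ref{heat}) and the uniform bound of Lemma \ref{upper} give
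\[
\sum_{z\in\Gamma}(1+\ell(z))^Nu_z(T,x,y_0)\le C\,p(T)\,\frac{\exp\big((\gamma(V_\lambda)+\varepsilon)/\tau\big)}{\chi_0(\tau)} .
\]
Comparing the two estimates as $\tau\to0$, we obtain $\gamma(V_\lambda)+\varepsilon\ge\gamma_b$ for every $\varepsilon>0$. \qed

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $\g$ be a simple Lie algebra, let $k+h^\vee\in\Q_{>0}$, and put $b_k=b(k\Lambda_0)$. Every weight $\lambda$ of level $k$ satisfies $b(\lambda)\le b_k$, and the following are equivalent:
\begin{enumerate}
\item[(1)] $L(\lambda)$ is an $L(k,0)$--module;
\item[(2)] $b(\lambda)=b_k$;
\item[(3)] $b(\lambda^+)=b_k$, and the label of $\lambda$ lies in the left cell of $w_0$.
\end{enumerate}
Moreover, the growth of $L(k,0)$ is $\frac{\pi^2}6\big(\dim\g-\frac{12\,b_k}{k+h^\vee}\big)$.
\end{theorem}
\pf The algebra $L(k,0)$ is a quotient of $V_{\lambda^+}$. So Lemmas \ref{fund} and \ref{mono} give
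\begin{equation}\label{chain}
\gamma(L(k,0))\le\gamma(V_{\lambda^+})=\gamma_{b(\lambda^+)}\le\gamma_{b(\lambda)}\le\gamma(V_\lambda).
\end{equation}
If (1) holds, the two ends are equal. Taking $\lambda=k\Lambda_0$, we find that $\gamma(L(k,0))=\gamma_{b_k}$ and that the label of $k\Lambda_0$ lies in the left cell of its $w_0$. Now (\ref{chain}) shows that $b(\lambda)\le b(\lambda^+)\le b_k$ for all $\lambda$, and that (1) implies (2). By Lemma \ref{mono}, (2) implies (3).

Assume (3). Then $\gamma(V_\lambda)=\gamma_{b_k}$ by Lemma \ref{fund}. By Lemma \ref{socle} there is $\mu$ in the orbit of $k\Lambda_0$ with $I_\mu=I_\lambda$. Lemma \ref{fund} gives $\gamma_{b(\mu)}\le\gamma(V_\mu)=\gamma_{b_k}$, so $b(\mu)=b_k$. Thus $\mu$ satisfies (3), and the labels of $\mu$ and $k\Lambda_0$ lie in the same left cell. By Lemma \ref{twist}, $I_\lambda=I_\mu=I_{k\Lambda_0}$. This is the maximal ideal of $V$, so (1) holds. \qed

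If $k$ is admissible, the label of $k\Lambda_0$ is $1$ and its orbit is the regular one. This is the case treated in [AM] and [Ar]. The converse of the Adamovi\'c--Milas conjecture also follows.

\begin{theorem}
Let $k\in\C$, $k\ne-h^\vee$. Then $L(k,0)$ is rational in the category $\cO$ if and only if $k$ is admissible.
\end{theorem}
\pf The ``if'' part is [Ar]. If $\kappa\notin\Q_{>0}$, every $L(\lambda)$ is a module, so there are infinitely many irreducible modules.

Let $\kappa\in\Q_{>0}$ with $k$ not admissible, and consider the orbit of $k\Lambda_0$. If $W_0$ were trivial, the label of $k\Lambda_0$ would be $1$ by Theorem \ref{main}. Then $k\Lambda_0$ would be regular dominant and $k$ would be admissible. So $W_0\ne1$. Since $W$ is irreducible, there are noncommuting simple reflections $s=s_\beta\notin W_0$ and $s'\in W_0$.

Put $z=sw_0$. Then $C_z$ occurs in $C_sC_{w_0}$, and $C_{w_0}$ occurs in $C_{s'}C_z$. So $L_z$ is an $L(k,0)$--module. As in the proof of Lemma \ref{twist}, we pass to an orbit in which $\beta$ is simple for $\hg$. There $T_\beta L_z$ is an $L(k,0)$--module in $\cO$ with subquotient $L_{w_0}$. By construction $e_\beta$ acts surjectively on $T_\beta L_z$. It does not act surjectively on $L_{w_0}$, which is integrable for the $sl_2$ of $\beta$. So $L_{w_0}$ is not a quotient, and $T_\beta L_z$ is not completely reducible. \qed

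\section{Other irreducible modules and explicit lists}

\subsection{Modules with arbitrary top level}

For an irreducible $\g$--module $U$, let $L(k,U)$ be the irreducible $\Z_{\ge0}$--graded $V$--module with top level $U$. Let $U(\mu)$ be the irreducible $\g$--module of highest weight $\mu$.

\begin{corollary}
The irreducible $\Z_{\ge0}$--graded $L(k,0)$--modules are the $L(k,U)$ such that $\mathrm{Ann}\,U=\mathrm{Ann}\,U(\mu)$ for some $\mu\in\h^*$ with $b(k\Lambda_0+\mu)=b_k$.
\end{corollary}
\pf The Zhu algebra of $L(k,0)$ is a quotient of $U(\g)$ [FZ]. So whether $L(k,U)$ is an $L(k,0)$--module depends only on $\mathrm{Ann}\,U$. By Duflo's theorem this ideal equals $\mathrm{Ann}\,U(\mu)$ for some $\mu$. Apply Theorem \ref{main}. \qed

\subsection{The case $\g=sl_n$}

Let $k+n=p/q>0$ in lowest terms, and write $n=ap+r$ with $0\le r<p$. Let $(x_1,\dots,x_n)$ be the finite part of $\lambda+\hat\rho$, extended to $i\in\Z$ by $x_{i+n}=x_i-p/q$. A {\em string} is a sequence of integers $i_1<\dots<i_m$ with $x_{i_{l+1}}-x_{i_l}\in\Z_{\ge0}$ for all $l$. Divide $\{1,\dots,n\}$ into classes $C$ according to the value of $x_i$ modulo $\frac1q\Z$. Let $d_j(C)$ be the largest number of elements of $C$ that can be covered modulo $n$ by $j$ strings.

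\begin{theorem}
The module $L(\lambda)$ is an $L(k,0)$--module if and only if
\[
\sum_Cd_j(C)=ja+\min(j,r)\qquad(j=1,\dots,p).
\]
\end{theorem}
\pf The factor of $W$ belonging to $C$ is the affine symmetric group on $|C|$ letters. It acts on the ordered set $\{i\in\Z:x_i\in x_c+\Z\}$, for a fixed $c\in C$. The inversions of the inverse of the label are the pairs $i<j$ with $x_j-x_i\in\Z_{\ge0}$.

By the description of cells in type $\widetilde A$ ([Sh], [L3]), the differences $d_j(C)-d_{j-1}(C)$ are therefore the column lengths of the Jordan type of the orbit for this factor. The level sets of $x$ at $p$ consecutive values are strings covering $C$, so all Jordan blocks have size at most $p$.

Let $\pi$ be the partition of $n$ formed by the blocks of all the factors. Its first $j$ columns contain $\sum_Cd_j(C)$ boxes, and
\[
b(\lambda)=\sum_i(\pi_i^3-\pi_i)/12q^2 .
\]
Among partitions with parts at most $p$, this expression has its unique maximum at $(p^a,r)$, by convexity. The maximum is attained: take for $x$ a sequence of blocks $(c,c-1,c-2,\dots)$ of lengths $p,\dots,p,r$ with generic initial values. By Theorem \ref{main}, $L(\lambda)$ is an $L(k,0)$--module exactly when $\pi=(p^a,r)$. \qed

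For $n=2$ and $p\ge2$ the condition says that $x_1-x_2\in\frac1q\Z$ and that there is no string of length two. This is the list of [AM].

\subsection{An example in type $B_3$}

Let $\g$ be of type $B_3$ and $k=-2$, so that $\kappa=3$. For integral weights $\Phi$ is of type $C_3$. The values $m_i=\langle\lambda^++\hat\rho,\alpha_i^\vee\rangle$ satisfy $m_0+m_1+2m_2+m_3=3$. They cannot all be positive, and only $(1,1,0,1)$ has a single zero. It gives the subregular orbit $(4,2)$, with $b=11/4$. The left cell of $s_2$ consists of the seven elements with a unique reduced expression, ending in $s_2$.

For non-integral weights, the largest possible value of $b$ is again $11/4$. It occurs only for the regular orbit of $\Phi=C_2\times C_1$, that is, for regular dominant weights with this $\Phi$. The finite part of $\lambda+\hat\rho$ is then obtained by inserting $1$ or $2$ at any of the three places in $(\frac32,\frac12)$. This gives six weights.

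So there are $13$ irreducible modules in $\cO$, the number found in [ADFLM] from explicit singular vectors.

\section{Connection with the conjecture of Shan, Yan and Zhao}

Shan, Yan and Zhao [SYZ, Conjecture 5.2.1] predict that the vacuum block of $L(k,0)$--modules realizes the dual of a left cell module, with the irreducible modules as the basis. Theorem \ref{main} proves the part of this prediction that concerns irreducible modules and their characters, in all types and for all denominators.

\begin{corollary}
Let $\Gamma$ be the left cell of $w_0$ for the orbit of $k\Lambda_0$. The irreducible $L(k,0)$--modules in the vacuum block are the $L_z$ with $z\in\Gamma$. Under the action $w'\ch M(w\cdot\lambda^+)=\ch M(w'w\cdot\lambda^+)$, the formal linear combinations of their characters form the dual of the left cell module of $\Gamma$.
\end{corollary}
\pf The first statement is Theorem \ref{main}(3). A simple reflection $s$ sends $\ch L_z$ to (\ref{Wact}). For $z\in\Gamma$, a nonzero term has $z\le_Ly'\le_Lw_0$, so $y'\in\Gamma$. The resulting matrix is the transpose of the matrix of $s$ on the cell module. \qed

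We make no claim about finite length in this block, and hence none about its abstract Grothendieck group. We believe that related results on highest weight modules and affine cells have been announced by Dhillon and F\ae rgeman, but we know of no written account.

\end{document}
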